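\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\VG}{V\mathcal{G}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dlink}{\mathrm{lk}{\downarrow}}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{A Short Proof that R\"over's Group is of Type $F_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{R\"over's group, Grigorchuk's group, contracting groups, finiteness properties}

\begin{abstract}
We give a short proof of the theorem of Belk and Matucci that R\"over's group $\VG$ has type $F_\infty$. The proof uses a single complex, whose points are partitions of unity on the Cantor set. Straight-line homotopies show that it is contractible, and its descending links can be read off from coordinates. The same argument shows that the R\"over--Nekrashevych group of every contracting self-similar group has type $F_\infty$, as conjectured by Nekrashevych.
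\end{abstract}

\maketitle

\section{Introduction}

Thompson's group $V$ and the first Grigorchuk group $\G$ both act on the Cantor set, and together they generate a group $\VG$. R\"over introduced this group in \cite{Rover} and showed that it is simple and finitely presented.

A group is of \newword{type $\boldsymbol{F_\infty}$} when it is the fundamental group of an aspherical CW complex whose skeleta are all finite. Brown established this property for $V$ in \cite{Brown}. Our purpose is to give a short proof of the corresponding result for $\VG$, which is due to Belk and Matucci \cite{BM}.

\begin{maintheorem}
The group $\VG$ is of type $F_\infty$.
\end{maintheorem}

The proof in \cite{BM} passes from a poset to a subcomplex in the style of Stein \cite{Stein}, and then reassembles the simplices of that subcomplex into polysimplices. These steps depend on calculations with cosets of the subgroup $\{\id,b,c,d\}$ of $\G$. The method has since been placed in general frameworks by Skipper and Zaremsky \cite{SZ}, Farley and Hughes \cite{FH}, and Farley \cite{Farley2}. A different proof, the simplest previously known to us, is due to Belk, Hyde and Matucci \cite{BHM}. They apply Morse theory to a complex of germs on which $\VG$ acts with infinite stabilizers. To deal with the stabilizers they need Brown's theorem for $V$, as well as its analogue for the stabilizers in $V$ of finite sets of rational points.

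The proof below uses one complex, has finite stabilizers, and assumes no finiteness property of $V$. As in \cite{FH}, a vertex is a partition of the Cantor set into parametrized pieces. However, we do not identify parametrizations modulo a subgroup. Instead we join two of them when they differ by an element of the nucleus $\{\id,a,b,c,d\}$, and we fill in cells by taking partitions of unity. The cells are then cut out by linear equations, so they fit together automatically, and splitting a piece in half is a linear map. Apart from the elementary relations among $a,b,c,d$, the only results we quote are Brown's criterion and the Bestvina--Brady Morse lemma.

Several of the ideas are borrowed. Our complex is a cross between Farley's cube complex for $V$ (see \cite{Farley1}) and the Rips complex of the nucleus, which Nekrashevych used in \cite[Section~6]{NekModels} to approximate limit spaces. We contract it by moving the largest pieces first, much as one contracts the Rips complex of a hyperbolic group. The use of non-simplicial cells to obtain flag descending links comes from \cite{BM}, and the induction that gives their connectivity is due to Belk and Forrest \cite{BF}.

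Nekrashevych \cite{NekCuntz} associated a group $V_r(G)$ to every self-similar group $G$ over an alphabet of $r$ letters. For contracting $G$, he proved that $V_r(G)$ is finitely presented and conjectured that it is of type $F_\infty$ \cite{NekFP}. This is known for \v{S}uni\'c groups \cite{SZ} and for bounded automata groups \cite{BHM}. Bartholdi and Geoghegan announced an approach to the general case, but according to \cite{BHM} it did not lead to a complete proof. Our argument needs nothing about $\G$ beyond contraction, and so it proves the conjecture as well (Theorem~\ref{thm:Contracting}).

\section{Notation and Background}

This section describes $\VG$ in the form that we need. Its contents are standard, but we include the short proofs. Our conventions are as follows.
\begin{itemize}
\item Maps act on the left, and juxtaposition means composition.
\item The Cantor set $C$ is the set of infinite sequences in the letters $0$ and $1$.
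\item A finite word $w$ also denotes the map $C\to C$ given by $\xi\mapsto w\xi$. The image $w(C)$ is called a \newword{cone}.
\end{itemize}
In this notation, \newword{Thompson's group $V$} consists of the homeomorphisms $f$ of $C$ such that $fu$ is a word for all sufficiently long words $u$.

\subsection{Grigorchuk's group}
The group $\G$ is generated by the homeomorphisms $a,b,c,d$ of $C$ determined by
\begin{align*}
a0&=1, & b0&=0a, & c0&=0a, & d0&=0,\\
a1&=0, & b1&=1c, & c1&=1d, & d1&=1b.
\end{align*}
Here $a^2=\id$, and $\{\id,b,c,d\}$ is a Klein four-group \cite[Chapter~VIII]{Harpe}. For every $g\in\G$ and every word $u$, these rules give
\[
gu \;=\; g[u]\,g|_u,
\]
where $g[u]$ is a word of the same length as $u$, and the \newword{section} $g|_u$ lies in $\G$. The set $N=\{\id,a,b,c,d\}$ is the \newword{nucleus} of $\G$.

\begin{proposition}\label{prop:Nucleus}
The set $N$ contains $\id$ and is closed under inverses and sections. For each $g\in\G$, we have $g|_u\in N$ for all sufficiently long words $u$.
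\end{proposition}

\begin{proof}
The first statement is clear. A shortest expression for $g$ in the generators, say of length $\ell$, alternates between $a$ and elements of $\{b,c,d\}$. In the sections $g|_0$ and $g|_1$, each $a$ contributes nothing and each other factor contributes at most one generator. These sections therefore have length at most $(\ell+1)/2$, which is less than $\ell$ unless $g\in N$. The second statement follows by induction.
\end{proof}

\subsection{Charts and R\"over's group}
Call a map $C\to C$ \newword{standard} if it has the form $wg$, with $w$ a word and $g\in\G$. In this case $wgu=w\,g[u]\,g|_u$ is standard for every word $u$.

\begin{definition}
A \newword{chart} is an injection $\varphi\colon C\to C$ such that $\varphi u$ is standard for all sufficiently long words $u$. A \newword{frame} of \newword{rank} $n$ is a set of $n$ charts whose images partition $C$.
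\end{definition}

There are countably many charts, and the image of each is a finite union of cones. If $\varphi$ and $\psi$ are charts then so is $\varphi\psi$, because for long $u$ we have $\psi u=wg$ with $w$ long enough that $\varphi w$ is standard.

\begin{proposition}\label{prop:Bijective}
The elements of $\VG$ are exactly the bijective charts.
\end{proposition}

\begin{proof}
Elements of $V$ and of $\G$ are charts, and hence so are their products.

For the converse, let $g_{(w)}$ be the homeomorphism that satisfies $g_{(w)}w=wg$ and is the identity off $w(C)$. We have $a_{(0)},a_{(1)}\in V$, and
\[
b_{(1)}=d,\qquad c_{(1)}=a_{(0)}b,\qquad d_{(1)}=a_{(0)}c.
\]
Thus $g_{(1)}\in\VG$ for all $g\in\G$. Conjugating by $V$ gives $g_{(w)}\in\VG$ for every nonempty word $w$. Now let $\gamma$ be a bijective chart, and choose $m\geq1$ so that $\gamma u=w_ug_u$ is standard for all words $u$ of length $m$. The equations $fu=w_u$ define an element $f\in V$, and $\gamma=f\prod_u (g_u)_{(u)}$ lies in $\VG$.
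\end{proof}

In particular, $\VG$ acts on charts by $\varphi\mapsto\gamma\varphi$.

\begin{corollary}\label{cor:Transitive}
Any two frames of the same rank lie in the same $\VG$-orbit.
\end{corollary}

\begin{proof}
Given frames $\{\varphi_1,\ldots,\varphi_n\}$ and $\{\varphi_1',\ldots,\varphi_n'\}$, define a bijection $\gamma$ of $C$ by $\gamma\varphi_i=\varphi_i'$. For words $u$ of a fixed large length we can write $\varphi_iu=wg$ and $\varphi_i'u=w'g'$, so that $\gamma w=w'g'g^{-1}$ is standard. The finitely many cones $w(C)$ obtained in this way cover $C$, so $\gamma$ is a chart.
\end{proof}

\section{The Complex of Partitions of Unity}

Here we construct a complex $X$ on which $\VG$ acts with finite stabilizers, and we prove that it is contractible.

\begin{definition}
A chart $\psi$ is a \newword{twin} of a chart $\varphi$ if $\psi\in\varphi N$, and is a \newword{child} of $\varphi$ if $\psi\in\varphi xN$ for some letter $x$. Two charts are \newword{compatible} if they are disjoint (that is, have disjoint images), or they are twins, or one is a child of the other. A finite set of pairwise compatible charts is \newword{admissible}.
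\end{definition}

The twin relation is reflexive and symmetric, though not transitive. If two compatible charts are not disjoint, then their images are nested. They are twins if the images are equal, and otherwise the smaller is a child of the larger.

We work in the real vector space with basis the set of all charts. The \newword{support} of a vector $t=\sum t_\varphi\varphi$ is the finite set of charts $\varphi$ with $t_\varphi\neq0$. We call $t$ a \newword{partition of unity} if all $t_\varphi\geq0$ and
\begin{equation}\label{eq:Unity}
\sum_{\varphi\,:\,\xi\in\varphi(C)}t_\varphi \;=\; 1\qquad\text{for every }\xi\in C.
\end{equation}
We identify each frame with the sum of its members, which is a partition of unity.

\begin{definition}
For an admissible set $S$, let $P(S)$ be the set of partitions of unity with support contained in $S$. Let $X$ be the union of all the sets $P(S)$.
\end{definition}

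The set $P(S)$ is bounded, and is the intersection of an affine subspace of $\R^S$ with the nonnegative orthant. It is therefore a convex polytope, possibly empty, whose faces are the sets $P(T)$ with $T\subseteq S$. Since $P(S)\cap P(T)=P(S\cap T)$ for all admissible $S$ and $T$, these polytopes make $X$ into an affine cell complex, to which we give the weak topology. The \newword{support of a cell} is the union of the supports of its vertices, that is, the smallest $S$ for which the cell equals $P(S)$.

The action of $\VG$ on charts preserves compatibility, so it extends linearly to a cellular action on $X$.

\begin{proposition}\label{prop:Action}
The vertices of $X$ are the frames, and every cell has finite stabilizer. For each $n$, the cells whose vertices all have rank at most $n$ form an invariant subcomplex $X_n$ with finitely many orbits of cells.
\end{proposition}

\begin{proof}
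Every frame $v$ is a vertex, since $P(v)=\{v\}$. Now let $S$ be the support of a cell. The images of the members of $S$ cover $C$, and any two are nested or disjoint. Choosing one chart for each maximal image therefore gives a frame $v\subseteq S$. This is a vertex of the cell, and in particular every $0$-cell is a frame.

Each member of $S$ is a twin or child of a member of $v$, so a given $v$ arises from only finitely many cells. By Corollary~\ref{cor:Transitive}, it follows that $X_n$ has finitely many orbits of cells. Finally, the stabilizer of the cell permutes the finite set $S$, and it does so faithfully because the images cover $C$.
\end{proof}

We turn to contractibility. The \newword{size} of a chart is the measure of its image, where the cone of a word of length $m$ has measure $2^{-m}$. For a finite nonempty set $F$ of charts, let $X(F)$ be the finite subcomplex of $X$ consisting of points with support in $F$. Let $F'$ be obtained from $F$ by replacing every chart $\varphi$ of the largest size with $\varphi0$ and $\varphi1$.

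\begin{lemma}\label{lem:Push}
The inclusion $X(F)\to X$ is homotopic to a map into $X(F')$.
\end{lemma}

\begin{proof}
Let $M$ be the set of charts of largest size in $F$. We claim that if $S\subseteq F$ is admissible, then so is
\[
S^+ \;=\; S\cup\{\psi0,\psi1\mid \psi\in S\cap M\}.
\]
Let $\psi\in S\cap M$, let $y$ be a letter, and let $\varphi\in S$. We must check that $\psi y$ is compatible with $\varphi$, and also with $\varphi0$ and $\varphi1$ if $\varphi\in M$. This is clear if $\varphi$ and $\psi$ are disjoint. Since $\psi$ has the largest size, two cases remain.
\begin{itemize}
\item If $\varphi$ is a child of $\psi$, then $\varphi\notin M$, and $\varphi$ is either a twin of $\psi y$ or disjoint from it.
\item If $\psi=\varphi s$ with $s\in N$, then $\psi y=\varphi\,s[y]\,s|_y$ with $s|_y\in N$. Thus $\psi y$ is a child of $\varphi$, a twin of one of $\varphi0,\varphi1$, and disjoint from the other.
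\end{itemize}
This proves the claim.

Let $D\colon\R^F\to\R^{F'}$ be the linear map that sends each $\varphi\in M$ to $\varphi0+\varphi1$ and fixes the other members of $F$. It takes partitions of unity to partitions of unity. If $t\in P(S)$ with $S\subseteq F$ admissible, then the segment from $t$ to $Dt$ lies in the cell $P(S^+)$. Hence the straight-line homotopy from the inclusion to $D$ stays in $X$.
\end{proof}

\begin{lemma}\label{lem:Eventually}
Some term of the sequence $F,F',F'',\ldots$ is admissible.
\end{lemma}

\begin{proof}
Every chart that occurs has the form $\varphi u$, with $\varphi\in F$ and $u$ a word. Only finitely many such charts exceed any given positive size, and the largest size drops at each step, so the largest size tends to $0$. Only finitely many of the $\varphi u$ are not standard, so eventually all members of our set are standard. A standard chart has size a power of $1/2$ and splits into standard charts of half that size, so after further steps all members have the same size.

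We may therefore assume that $F$ consists of standard charts of equal size. Then $m$ more steps produce the set of all $\varphi u$ with $\varphi\in F$ and $u$ of length $m$. Any two members $\varphi,\psi$ of $F$ are either disjoint or satisfy $\psi=\varphi g$ for some $g\in\G$. In the second case $\psi u=\varphi\,g[u]\,g|_u$, and Proposition~\ref{prop:Nucleus} gives $g|_u\in N$ once $m$ is large. Then, for $u'$ of length $m$, the charts $\psi u$ and $\varphi u'$ are twins if $u'=g[u]$ and are disjoint otherwise. Since $F$ is finite, one value of $m$ works for all pairs.
\end{proof}

\begin{proposition}\label{prop:Contractible}
The space $X$ is contractible.
\end{proposition}

\begin{proof}
Any map from a sphere to $X$ has image in some $X(F)$. By Lemmas \ref{lem:Push} and~\ref{lem:Eventually}, it is homotopic to a map into $X(S)$ for an admissible set $S$, and $X(S)=P(S)$ is convex. Now apply Whitehead's theorem.
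\end{proof}

\section{A Morse Function}

We will use the following forms of two standard results. The first is Brown's criterion \cite[Theorems 2.2 and~3.2]{Brown}, and the second is the Morse lemma \cite[Lemma~2.5 and Corollary~2.6]{BB}.

\begin{theorem}[Brown]\label{thm:Brown}
Let a group $\Gamma$ act cellularly, with finite cell stabilizers, on a contractible complex $Y$. Suppose that $Y$ is the union of invariant subcomplexes $Y_1\subseteq Y_2\subseteq\cdots$, each with finitely many orbits of cells. Suppose also that, for each $k$ and all large $n$, the complex $Y_n$ lies in a $k$-connected subcomplex of some $Y_m$. Then $\Gamma$ is of type $F_\infty$.
\end{theorem}

By a \newword{Morse function} on an affine cell complex $Y$ we mean a map $h\colon Y\to\R$ that is affine on each cell, is non-constant on each cell of positive dimension, and takes positive integer values on vertices. Let $Y^{\leq j}$ be the union of the cells on which $h\leq j$. The \newword{descending link} $\dlink(v)$ of a vertex $v$ is its link in $Y^{\leq h(v)}$.

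\begin{theorem}[Bestvina, Brady]\label{thm:Morse}
Let $h$ be a Morse function on a contractible affine cell complex $Y$. If\/ $\dlink(v)$ is $k$-connected for every vertex $v$ with $h(v)>j$, then $Y^{\leq j}$ is $k$-connected.
\end{theorem}

Rank does not give a Morse function on $X$, since it is unchanged when a chart is replaced by a twin. To break these ties, give each chart a \newword{weight}
\[
\wt(\varphi)\in\{5,6,7,8,9\}
\]
so that distinct twins have distinct weights. This can be done one chart at a time, because there are countably many charts and each has only four twins other than itself. The values are chosen so that any two charts together outweigh any single chart. Define the \newword{height} of a point $t\in X$ by
\[
h(t) \;=\; \sum_\varphi t_\varphi\wt(\varphi).
\]
This function is not $\VG$-invariant. However, a frame of rank $n$ has height between $5n$ and $9n$, so
\begin{equation}\label{eq:Sandwich}
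X_n \;\subseteq\; X^{\leq 9n} \;\subseteq\; X_{2n},
\end{equation}
and this will be enough for Theorem~\ref{thm:Brown}.

\begin{definition}
A \newword{move} at a frame $v$ is a chart $\psi\notin v$ such that $v\cup\{\psi\}$ is admissible and $\psi(C)$ contains the image of some member of $v$. Its \newword{base} $B(\psi)$ is the set of members of $v$ whose images meet $\psi(C)$.
\end{definition}

Since the members of $v$ are disjoint and one of them has image inside $\psi(C)$, none has image properly containing $\psi(C)$. So the images of the members of $B(\psi)$ partition $\psi(C)$, and $B(\psi)$ consists either of one twin of $\psi$ or of two children of $\psi$. Replacing $B(\psi)$ by $\psi$ gives a frame $v_\psi$. By the choice of weights, $h(v_\psi)\neq h(v)$ in the first case and $h(v_\psi)<h(v)$ in the second. We call $\psi$ \newword{descending} if $h(v_\psi)<h(v)$.

\begin{proposition}
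The height $h$ is a Morse function on $X$.
\end{proposition}

\begin{proof}
Clearly $h$ is affine on cells and is a positive integer at each vertex. Suppose a cell $P(S)$ has two distinct vertices $v$ and $v'$. Then there are distinct charts $\varphi\in v$ and $\psi\in v'$ whose images meet, and by symmetry we may assume that $\varphi(C)\subseteq\psi(C)$. Now $\psi$ is a move at $v$, so $v$ and $v_\psi$ are points of $P(S)$ with different heights.
\end{proof}

\section{Descending Links}

It remains to identify the descending links and estimate their connectivity.

\begin{lemma}\label{lem:Link}
For every frame $v$, the link $\dlink(v)$ is the finite flag complex whose vertices are the descending moves at $v$ and whose simplices are the admissible sets of such moves.
\end{lemma}

\begin{proof}
There are finitely many moves $\psi$ at $v$, because either $\psi$ is a twin of a member of $v$, or both $\psi0$ and $\psi1$ are.

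Let $\sigma$ be an admissible set of descending moves. For vectors supported in $v\cup\sigma$, equation~\eqref{eq:Unity} says that $t_\varphi=1-\sum_{\psi\in\sigma:\,\varphi\in B(\psi)}t_\psi$ for each $\varphi\in v$, or equivalently that
\[
t \;=\; v+\sum_{\psi\in\sigma}t_\psi\,(v_\psi-v).
\]
Hence $h\leq h(v)$ on $P(v\cup\sigma)$. Moreover, the numbers $t_\psi$ for $\psi\in\sigma$ are affine coordinates on this cell, in which $v$ is the origin and the only constraints near $v$ are $t_\psi\geq0$. So the link of $v$ in $P(v\cup\sigma)$ is the simplex with vertex set $\sigma$, and its faces correspond to the cells $P(v\cup\tau)$ with $\tau\subseteq\sigma$.

Conversely, let $P$ be a cell containing $v$ on which $h\leq h(v)$, and let $S$ be its support. We must show that every $\psi\in S\setminus v$ is a descending move. If $\psi$ is not a move, then it is a child of some $\varphi\in v$. Choose a vertex $v'$ of $P$ with $\psi\in v'$. Then $\varphi$ is a move at $v'$, whose base consists of two children $\psi,\psi'\in S$. Replacing $\varphi$ by $\psi$ and $\psi'$ in $v$ gives a vertex of $P$ higher than $v$, a contradiction. Thus $\psi$ is a move at $v$, and it is descending because $v_\psi\in P$.
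\end{proof}

The induction in the next proof is that of Belk and Forrest \cite{BF}, which is also used in \cite{BM}.

\begin{proposition}\label{prop:Connected}
If $k\geq0$ and $v$ is a frame of rank at least $4k+6$, then $\dlink(v)$ is $k$-connected.
\end{proposition}

\begin{proof}
Write $v=\{\varphi_1,\ldots,\varphi_n\}$, and for $1\leq i\leq 2k+3$ define a chart $\psi_i$ by
\[
\psi_i0=\varphi_{2i-1}\qquad\text{and}\qquad\psi_i1=\varphi_{2i}.
\]
These are descending moves with disjoint bases. Moves with disjoint bases have disjoint images and are therefore compatible. So the $\psi_i$ span a simplex of $\dlink(v)$, and since a base has at most two members, every other vertex is adjacent to all but at most two of the $\psi_i$.

We show by induction on $m\geq0$ that any full subcomplex $L$ of $\dlink(v)$ containing more than $2m$ of the $\psi_i$ is $(m-1)$-connected. For $m=0$ this says that $L$ is nonempty. For $m\geq1$, start with the simplex spanned by the $\psi_i$ that lie in $L$, and add the other vertices of $L$ one at a time. As $L$ is a flag complex, each step attaches a cone over the full subcomplex spanned by the earlier neighbors of the new vertex. That subcomplex contains more than $2(m-1)$ of the $\psi_i$, so it is $(m-2)$-connected, and coning it off preserves $(m-1)$-connectivity. This completes the induction. Now take $L=\dlink(v)$ and $m=k+1$.
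\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $k\geq0$ and $n\geq4k+6$. A vertex of height greater than $9n$ has rank greater than $n$, so its descending link is $k$-connected. By Proposition~\ref{prop:Contractible} and Theorem~\ref{thm:Morse}, the complex $X^{\leq9n}$ is $k$-connected. By \eqref{eq:Sandwich} and Proposition~\ref{prop:Action}, the subcomplexes $X_n$ satisfy the hypotheses of Theorem~\ref{thm:Brown}. Therefore $\VG$ is of type $F_\infty$.
\end{proof}

\section{Contracting Groups}

Now let $C$ be the space of sequences in an alphabet of $r\geq2$ letters, and let $G$ be a group of automorphisms of the rooted tree of finite words, acting on $C$. The group $G$ is \newword{self-similar} if it contains all sections of its elements. It is \newword{contracting} if, in addition, there is a finite set $N_0\subseteq G$ such that each $g\in G$ has $g|_u\in N_0$ for all sufficiently long $u$. Define charts as before, with $G$ in place of $\G$. The \newword{R\"over--Nekrashevych group} $V_r(G)$ is the group of bijective charts.

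\begin{theorem}\label{thm:Contracting}
If $G$ is a contracting self-similar group, then $V_r(G)$ is of type~$F_\infty$.
\end{theorem}

\begin{proof}
Let $N$ be the set of all sections of elements of $N_0\cup N_0^{-1}\cup\{\id\}$. By contraction each element of $G$ has finitely many sections, so $N$ is finite, say with $q$ elements. Proposition~\ref{prop:Nucleus} holds for this $N$, and Proposition~\ref{prop:Bijective} holds by definition. The remainder of the proof applies with the following changes of constants.
\begin{itemize}
\item A chart $\varphi$ splits into the $r$ charts $\varphi x$, and the cone of a word of length $m$ has measure $r^{-m}$.
\item Weights are chosen from $\{q,\ldots,2q-1\}$, and $9n$ is replaced by $(2q-1)n$.
\item The base of a move consists of one twin or of $r$ children.
\item In Proposition~\ref{prop:Connected}, each $\psi_i$ joins $r$ members of $v$, and the induction concerns full subcomplexes containing more than $rm$ of the $\psi_i$. The conclusion holds when $v$ has rank at least $r\bigl(r(k+1)+1\bigr)$.\qedhere
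\end{itemize}
\end{proof}

\end{document}
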